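# Isoperimetric boundaries with prescribed singular set and mean curvature in every conformal class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected manifold of dimension $n+1\ge8$, let $K\subset\mathbb R^{n-7}$ be a nonempty compact set, and let $H\in\mathbb R$. We show that every conformal class on $M$ contains a smooth metric with an isoperimetric region whose boundary has mean curvature $H$ and whose singular set is a copy of $K$. The volumes of the region and of its complement can also be prescribed. We also prove that weak strict stability implies volume-constrained minimality in an $L^1$-neighbourhood, with a quadratic estimate, for a class of singular hypersurfaces. This class includes those with isolated singularities modelled on strictly stable, strictly minimising cones.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $n+1\ge 8$, and all metrics are $C^\infty$. The mean curvature of $\partial\Omega$ is the divergence of the outward unit normal. We write $|E|$ for volume and
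$$\mathcal F_H(E)=\operatorname{Per}(E)-H|E|.$$

Call a hypercone $\mathbf C\subset\mathbb R^{m+1}$ *strict* if it is non-flat, smooth away from $0$, area-minimising, strictly stable, and strictly minimising in the sense of [HS]. The Simons cone in $\mathbb R^8$ is strict.

### Previous results

An isoperimetric boundary is smooth outside a closed set of dimension at most $n-7$ [GMT, Mo]. Niu [N1] gave the first singular examples. Marshall-Stevens and Niu [MN1] gave examples whose singular sets are finite unions of closed manifolds. All of these are minimal hypersurfaces.

For $H\neq0$, the best previous result is due to Marshall-Stevens and Niu [MN2, Theorems 1 and 6]. They construct, for some metric on $M$, an isoperimetric boundary with non-zero mean curvature and *finitely many* singular points, modelled on given strict cones. They also construct stable constant mean curvature hypersurfaces that are singular along closed manifolds, but do not show that these are isoperimetric.

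For $H=0$, Simon [S2] constructed stable minimal hypersurfaces whose singular set is an arbitrary closed subset of a linear subspace. He used quadratic cones and a special perturbation of the Euclidean metric. Liu [Liu] proved that these hypersurfaces minimise area, for suitable cones and parameters.

For smooth hypersurfaces, strict stability implies local minimality in a tubular neighbourhood [Wh, GB]. Morgan and Ros [MR] proved this in an $L^1$-neighbourhood, in ambient dimension at most seven. For minimal hypersurfaces with isolated singularities, the tubular statement is due to Smale [Sm] and Wang [Wa]; Wang needs only strictly minimising cones. For constant mean curvature and isolated singularities with strict cones, it is [MN2, Theorem 2]. The remark ending Section 2 of [MN2] asks for an $L^1$ version.

### New results

Let $G(\mathbf C)$ be the group of orthogonal maps preserving each of the two sides of $\mathbf C$. A *singular datum* $(\Gamma,K,\mathbf C)$ consists of:

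- a strict cone $\mathbf C\subset\mathbb R^{m+1}$;
- an embedded submanifold $\Gamma\subset M$ of dimension $n-m$, not necessarily compact, whose normal bundle has structure group reducible to $G(\mathbf C)$ (for example, a trivial normal bundle);
- an arbitrary nonempty compact set $K\subset\Gamma$.

**Theorem A.** *Let $g_*$ be any metric on $M$. Let $(\Gamma_i,K_i,\mathbf C_i)$, $1\le i\le \ell$, be singular data with the $K_i$ pairwise disjoint. Let $H\in\mathbb R$ and $v_-,v_+>0$. Then there are a smooth metric $g$ conformal to $g_*$ and an open set $\Omega\subset M$ with the following properties in $(M,g)$.*

1. *$|\Omega|=v_-$ and $|M\setminus\Omega|=v_+$.*
2. *The singular set of $\partial\Omega$ is exactly $\bigcup_iK_i$. At each point of $K_i$ the tangent cone is unique and congruent to $\mathbf C_i\times\mathbb R^{\dim\Gamma_i}$.*
3. *The regular part of $\partial\Omega$ has constant mean curvature $H$.*
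4. *There is $c>0$ such that every $E$ with $|E|=v_-$ satisfies*
$$\operatorname{Per}(E)\ge \operatorname{Per}(\Omega)+c\,|E\Delta\Omega|^2 ,$$
*after possibly replacing $E$ by its complement when $v_-=v_+$.*

*In particular, $\Omega$ is the unique isoperimetric region of its volume, up to complementation when $v_-=v_+$.*

Taking the Simons cone and a coordinate $(n-7)$-plane gives the following.

**Corollary.** *For every $H\in\mathbb R$ and every conformal class on $M$, every nonempty compact subset of $\mathbb R^{n-7}$ occurs as the singular set of an isoperimetric boundary of mean curvature $H$. In particular, every Hausdorff dimension in $[0,n-7]$ occurs.*

For $H\ne0$, the examples of [MN2] show that the bound $n-7$ is sharp only when $n=7$. Theorem A contains their existence theorem as the case $\dim\Gamma_i=0$. Even in that case it adds control of the conformal class and of the two volumes, and the estimate in (4).

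Our second theorem applies to *modelled* sets (Definition 5.1). These include every domain whose boundary has constant mean curvature and finitely many singular points, each with a multiplicity-one strict tangent cone. They also include the sets of Theorem A.

Let $\Sigma^\circ$ be the regular part of $\Sigma=\partial\Omega$. Let $\rho$ be the weight of Section 3; near an isolated singular point of a model with $\dim\Gamma=0$ it is the distance to that point. Let $\mathcal W$ be the completion of $C_c^\infty(\Sigma^\circ)$ for the squared norm $\int(|\nabla u|^2+\rho^{-2}u^2)$, and put
$$Q(u)=\int_{\Sigma^\circ}|\nabla u|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)u^2 .$$

**Theorem B.** *Let $\Omega\subset(M,g_*)$ be modelled, and suppose that $\Sigma^\circ$ has constant mean curvature $H$. Suppose $Q(u)>0$ for all nonzero $u\in\mathcal W$ with $\int u=0$. Then there are $c,\delta>0$ such that*
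$$\mathcal F_H(E)\ge\mathcal F_H(\Omega)+c\,|E\Delta\Omega|^2$$
*whenever $|E\Delta\Omega|\le\delta$ and $|E|=|\Omega|$. If $Q(u)>0$ for all nonzero $u\in\mathcal W$, the volume constraint can be dropped.*

Thin tubular neighbourhoods have small volume, so Theorem B contains [MN2, Theorem 2]. It also answers, for boundaries, the $L^1$ question raised there. The exponent $2$ is optimal, as one sees from normal graphs supported in $\Sigma^\circ$.

### Method and credits

We place a Hardt–Simon leaf in each normal fibre of $\Gamma$, at a scale vanishing to infinite order on $K$. This picture is Simon's [S2]. Slowly varying leaves and conformal corrections are also used, for minimal hypersurfaces, by Halavati and Spolaor [HaS]. We solve the mean curvature equation only *to infinite order* at $K$, which is possible for every metric and every $H$. A smooth conformal factor then absorbs the error.

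Minimality comes from a quantitative subcalibration, as in [DM]; subcalibrations are also the tool in [Liu]. Niu [N2] constructed one for each strict cone by solving a divergence equation along the leaves. We need a smooth one for a leaf, asymptotic to one for the cone.

Stabilising the regular part by a conformal factor goes back to [Sm]. Enlarging the metric away from the hypersurface was suggested by Morgan, and a non-conformal version is carried out in [MN1]. Theorem B uses the selection principle of [CL, AFM].

We fix a smooth even cutoff $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. The letters $c,C$ denote positive constants that may change from line to line.

## 2. A strict subcalibration for a Hardt–Simon leaf

Let $\mathbf C\subset\mathbb R^{m+1}$ be strict, with sides $E_\pm$ and unit normal pointing into $E_+$. Write $r=|x|$ and $\langle x\rangle=(1+r^2)^{1/2}$. The notation $O_\infty(r^a)$ means that the derivatives of each order $k\geq0$ are $O(r^{a-k})$ at infinity.

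Let $\mu_1<0$ and $\varphi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on the link. Strict stability says that
$$\gamma:=-\tfrac{m-2}2+\sqrt{\tfrac{(m-2)^2}4+\mu_1}\in\big(-\tfrac{m-2}2,\,0\big).$$

We use two known results.

**The foliation** ([HS, Theorems 2.1 and 3.2]; see also [N2, Section 2]). There are smooth, connected, properly embedded minimising hypersurfaces $S_\pm\subset E_\pm$, unique up to dilation. Each meets every ray in $E_\pm$ exactly once, transversally. After a dilation, $S_\pm$ is, outside a compact set, the normal graph over $\mathbf C$ of
$$u_\pm=\pm r^\gamma\varphi_1+O_\infty(r^{\gamma-\delta})\tag{2.1}$$
for some $\delta>0$. The bounds on higher derivatives follow from Schauder estimates. By uniqueness, $S_\pm$ are $G(\mathbf C)$-invariant. Put $S=S_+$.

**Right inverses.** For $\Xi=S$ or $\Xi=\mathbf C\setminus\{0\}$, let $L_\Xi=\Delta+|A|^2$. Let $C^\infty_\kappa(\Xi)$ be the Fréchet space with seminorms $\sup r^{k-\kappa}|\nabla^ku|$. For $\kappa>0$ outside a discrete set,
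$$L_\Xi:C^\infty_\kappa(\Xi)\to C^\infty_{\kappa-2}(\Xi)\quad\text{has a continuous linear right inverse.}\tag{2.2}$$

This follows from the theory of weighted Hölder spaces [MP, LM, Mar]. If $\kappa$ is not an indicial root, the operator $C^{2,\alpha}_\kappa\to C^{0,\alpha}_{\kappa-2}$ is an isomorphism on the cone. On $S$ it is Fredholm, with cokernel dual to the Jacobi fields that are $O(r^{2-m-\kappa})$. The quotient of such a field by the positive Jacobi field $x\cdot\nu\simeq r^\gamma$ tends to zero at infinity, so it vanishes by the maximum principle. Schauder estimates then give (2.2).

Call a smooth function or vector field $f$ on $\mathbb R^{m+1}$ *asymptotically homogeneous* (a.h.) *of degree $a$* if
$$f=f_\infty+O_\infty(r^{a-\delta})$$
for some $\delta>0$, where $f_\infty$ is smooth and $a$-homogeneous on $\mathbb R^{m+1}\setminus\{0\}$.

Let $s$ be the signed distance to $S$, negative at the origin, and let $\pi$ be the nearest point projection. By (2.1), there is a small $\tau_0>0$ such that $s$ and $\pi$ are smooth on the tube $\{|s|\le\tau_0\langle x\rangle\}$. On this tube they are a.h. of degree one, with the corresponding objects for $\mathbf C$ as limits. If $f$ vanishes on $S$, then in the tube
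$$\frac{f(x)}{s(x)}=\int_0^1\nabla s(x)\cdot\nabla f\big(x-t\,s(x)\nabla s(x)\big)\,dt.\tag{2.3}$$

We need one more identity, valid in any Riemannian manifold. Let $Z$ be a smooth unit vector field that equals the normal $\nu$ along a hypersurface $\Sigma$, and put $B=\nabla_\nu Z$. Then on $\Sigma$,
$$\partial_\nu\operatorname{div}Z=\operatorname{div}_\Sigma B-|B|^2-|A|^2-\operatorname{Ric}(\nu,\nu).\tag{2.4}$$
Indeed, $Z(\operatorname{div}Z)=\operatorname{div}(\nabla_ZZ)-\operatorname{tr}((\nabla Z)^2)-\operatorname{Ric}(Z,Z)$. Since $|Z|=1$, on $\Sigma$ we have $\operatorname{tr}((\nabla Z)^2)=|A|^2$ and $\operatorname{div}(\nabla_ZZ)=\operatorname{div}_\Sigma B-|B|^2$.

**Proposition 2.1.** *There are $\tau>0$, functions $d,p$ and a vector field $Z$ on $\mathbb R^{m+1}$ with the following properties. They are smooth and $G(\mathbf C)$-invariant, and $d,p,Z$ are a.h. of degrees $1,-2,0$ respectively. The function $d$ has the sign of $s$, and*
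$$|Z|\le1,\qquad Z=\nabla s\ \text{ on }S,\qquad \operatorname{div}Z=p\,d,\qquad p\ge c\langle x\rangle^{-2}.$$
*On $\{|s|\le4\tau\langle x\rangle\}$ we have $d=s$ and $|Z|=1$. Elsewhere $|d|\ge4\tau\langle x\rangle$.*

*Proof.* **Step 1: the foliation is $C^1$.** Let $F$ be homogeneous of degree $1-\gamma$, with $F=\pm1$ on $S_\pm$ and $F=0$ on $\mathbf C$. Near a point of $\mathbf C\setminus\{0\}$, the level set $\{F=\lambda\}$, where $\lambda=\pm t^{1-\gamma}$, is the graph of
$$t\,u_\pm(\cdot/t)=\lambda r^\gamma\varphi_1+\mathcal R .$$
By (2.1), $\nabla^k\mathcal R=O(|\lambda|^{1+\delta'})$ and $\partial_\lambda\nabla^k\mathcal R=O(|\lambda|^{\delta'})$, with $\delta'=\delta/(1-\gamma)$.

Thus the graph function and its tangential derivatives are jointly $C^1$ across $\lambda=0$, and the $\lambda$-derivative of the graph function is positive. By the inverse function theorem, $F$ and the leaf normal $\nu=\nabla F/|\nabla F|$ are both $C^1$ on $\mathbb R^{m+1}\setminus\{0\}$. Moreover $|\nabla F|\simeq r^{-\gamma}$ and $\operatorname{div}\nu=0$.

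It follows that
$$(F-1)/s\ge c\langle x\rangle^{-\gamma}.\tag{2.5}$$
In a thin tube about $S$, this is obtained by integrating $\nabla F$ along normal segments. Outside the tube it follows from homogeneity and compactness.

Put $j=1/|\nabla F|$. On $S_\pm$, Euler's identity and (2.1) give
$$j=\frac{|x\cdot\nu|}{1-\gamma}=r^\gamma\varphi_1+O_\infty(r^{\gamma-\delta}),$$
after decreasing $\delta$ if necessary. On $S_\pm$ we also have $\nabla_\nu\nu=-\nabla^{S_\pm}\log j$. Hence a field $W$ tangent to the leaves satisfies $\operatorname{div}W=j^{-1}\operatorname{div}_{S_\pm}(jW)$ there.

**Step 2: a tangent field with positive divergence.** Let $x^\top$ be the tangential part of $x$ on $S_\pm$. At infinity,
$$j^{-1}\operatorname{div}_{S_\pm}(jx^\top)=m+x^\top\cdot\nabla\log j\longrightarrow m+\gamma>2-\gamma .$$
The flux of $jx^\top$ out of $S_\pm\cap B_R$ is positive for large $R$. We can therefore make $\operatorname{div}_{S_\pm}(jx^\top)$ everywhere positive by adding a compactly supported smooth function of integral zero. Since $S_\pm$ is connected, this function equals $\operatorname{div}_{S_\pm}(jW_0)$ for a compactly supported tangent field $W_0$.

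Average $W_0$ over $G(\mathbf C)$, and extend $W=x^\top+W_0$ one-homogeneously. Near $\mathbf C$ it equals $x-(x\cdot\nu)\nu$, so it is $C^1$ away from $0$. We have $\operatorname{div}W\ge c$. After enlarging $R$, we also have $W=x^\top$ and $\operatorname{div}W\ge2-\gamma+c$ on $S_\pm\setminus B_R$.

Choose a smooth convex function $\mu$ that is constant on $[0,R]$ and satisfies $\mu(t)=t$ for large $t$. Let $\varrho$ be one-homogeneous and equal to $\mu(r)$ on $S_\pm$. Then $\varrho=r$ near $\mathbf C$. Also $0\le W\log\varrho\le1$, and $W\log\varrho=0$ on $S_\pm\cap B_R$.

Set $Y=(1+\varrho^2)^{(\gamma-2)/2}W$. Then
$$\operatorname{div}Y=(1+\varrho^2)^{\frac{\gamma-2}2}\Big(\operatorname{div}W-(2-\gamma)\frac{\varrho^2}{1+\varrho^2}\,W\log\varrho\Big)\ge c\langle x\rangle^{\gamma-2},$$
and $|Y|+\langle x\rangle|\nabla Y|\le C\langle x\rangle^{\gamma-1}$.

**Step 3: a $C^1$ subcalibration.** Put $V=(F-1)Y$, so that $|V|+\langle x\rangle|\nabla V|\le C$. For small $\eta>0$ define the unit field
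$$Z_0=\sqrt{1-\eta^2|V|^2}\;\nu+\eta V .$$
Since $Y$ is tangent to the leaves,
$$\operatorname{div}Z_0=\eta(F-1)\operatorname{div}Y+O\big(\eta^2|F-1|\langle x\rangle^{\gamma-2}\big).$$
Fix $\eta$ small. By (2.5),
$$(\operatorname{div}Z_0)/s\ge c\langle x\rangle^{-2}\qquad\text{off }S\cup\{0\}.\tag{2.6}$$

**Step 4: smoothing along the unbounded part of $\mathbf C$.** On $S$ let
$$B=\nabla_\nu Z_0=-\nabla^S\log j+\eta Y/j .$$
In the tube about $S$ set
$$Z_1=\frac{\nabla s+s\,B\circ\pi}{|\nabla s+s\,B\circ\pi|}.$$
This field is smooth. By the expansion of $j$, it is a.h. of degree zero.

On $S$ we have $\operatorname{div}Z_1=0$. The field $Z_0$ is smooth near each point of $S$, so (2.4) and (2.6) give
$$\partial_\nu\operatorname{div}Z_1=\partial_\nu\operatorname{div}Z_0\ge c\langle x\rangle^{-2}\quad\text{on }S.$$
Since $|\nabla^2\operatorname{div}Z_1|\le C\langle x\rangle^{-3}$, the field $Z_1$ satisfies (2.6) on $\{|s|\le2\tau_1\langle x\rangle\}$ for all small $\tau_1$, with a constant independent of $\tau_1$.

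Put $\chi_1=\chi(s/(\tau_1\langle x\rangle))$ and $Z_2=\chi_1Z_1+(1-\chi_1)Z_0$. The divergence of $Z_2$ contains the extra term $\nabla\chi_1\cdot(Z_1-Z_0)$, which we now estimate.

On the tube, $Z_0$ is a smooth function of $r^{\gamma-1}$, $r^{-2}$ and finitely many zero-homogeneous $C^1$ functions. So its derivative is uniformly continuous after rescaling by $\langle x\rangle$. The fields $Z_0,Z_1$ agree to first order along $S$. Therefore, uniformly on the support of $\nabla\chi_1$ as $\tau_1\to0$,
$$Z_1-Z_0=o(\tau_1),\qquad Z_i-\nabla s=O(\tau_1)\quad(i=0,1).$$
Both fields have unit length, so $(Z_1+Z_0)\cdot(Z_1-Z_0)=0$. Hence $\nabla s\cdot(Z_1-Z_0)=o(\tau_1^2)$, and
$$\nabla\chi_1\cdot(Z_1-Z_0)=o(\tau_1)\langle x\rangle^{-1}=o(1)\,|s|\langle x\rangle^{-2}.$$
Thus $Z_2$ satisfies (2.6) for a fixed small $\tau_1$.

Clearly $|Z_2|\le1$. At infinity, $Z_0$ is used only at a definite angle from $\mathbf C$, where its homogeneous ingredients are smooth. So $Z_2$ is smooth and a.h. at infinity.

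**Step 5: smoothing the rest.** The field $Z_2$ is smooth outside the compact set $\mathbf C\cap\{s\le-\tau_1\langle x\rangle\}$, which contains $0$. It is bounded, so its distributional divergence has no extra term at $0$.

Choose an invariant cutoff $\zeta$, equal to $1$ near this compact set and compactly supported in $\{s<-\tau_1\langle x\rangle/2\}$. Let $Z_2'$ be a radial mollification of $Z_2$, and put $Z=\zeta Z_2'+(1-\zeta)Z_2$.

For a fine mollification, both $Z_2$ and $Z_2'$ have divergence at most $-c$ on the support of $\zeta$. The term $\nabla\zeta\cdot(Z_2'-Z_2)$ is uniformly small. So $Z$ is smooth, $|Z|\le1$, and (2.6) holds for $Z$.

Finally let $d=\langle x\rangle\psi(s/\langle x\rangle)$. Here $\psi$ is smooth, odd and nondecreasing, equal to the identity on $[0,\tau_1/2]$ and constant on $[\tau_1,\infty)$. Put $\tau=\tau_1/8$ and $p=(\operatorname{div}Z)/d$. By (2.3), $p$ is a.h. of degree $-2$. ∎

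We will use the a.h. quantities
$$T=\frac{Z-\nabla d}{d},\qquad b=\frac{1-|Z|^2}{d^2}\ge0,$$
of degrees $-1$ and $-2$. They satisfy
$$\nabla d+d\,T=Z,\qquad |Z|^2+b\,d^2=1,\tag{2.7}$$
and $b=0$ where $|d|<4\tau\langle x\rangle$.

## 3. The model and its function spaces

Sections 3 and 4 are local near one singular datum $(\Gamma,K,\mathbf C)$.

Choose a smooth function $\vartheta:\Gamma\to[0,1]$ with zero set $K$, equal to $1$ outside a compact set. Put $\epsilon=e^{-1/\vartheta}$, with $\epsilon=0$ on $K$. Then $\epsilon$ is smooth and vanishes to infinite order on $K$. Off $K$, locally uniformly in charts on $\Gamma$,
$$|\partial^\beta\log\epsilon|\le C_{\beta,\theta}\,\epsilon^{-\theta}\qquad\text{for all }|\beta|\ge1,\ \theta>0.\tag{3.1}$$

Use Fermi coordinates $(x,y)$ for $g_*$, with $y\in\Gamma$ and $x\in\mathbb R^{m+1}$ normal. We use finitely many relatively compact charts, with fibre transition maps in $G(\mathbf C)$. Along $x=0$, the metric $g_*$ equals $\bar g=dx^2+g_*|_\Gamma$. Set
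$$\rho=(|x|^2+\epsilon(y)^2)^{1/2},\qquad U_\sigma=\{\rho<\sigma\}.$$
For small $\sigma$, the sets $U_\sigma$ form a neighbourhood basis of $K$ in $M$. Extend $\rho$ smoothly and positively to $M\setminus K$.

If $f$ is a.h. of degree $a$, define
$$f^\sharp(x,y)=\begin{cases}\epsilon(y)^a f(x/\epsilon(y)),&y\notin K,\\ f_\infty(x),&y\in K,\ x\neq0.\end{cases}$$
For invariant $f$ this does not depend on the chart. Vector fields give fields tangent to the fibres.

The *model hypersurface* is $\{d^\sharp=0\}$. Its slice over $y$ is $S_y=\epsilon(y)S$ if $y\notin K$, and $S_y=\mathbf C\setminus\{0\}$ if $y\in K$.

We carry along a parameter $h\in[-1,1]$, which will be the mean curvature. Let $\mathcal A^a$ be the space of smooth functions $f(x,y,h)$ on $(U_\sigma\setminus K)\times[-1,1]$, for some $\sigma>0$, such that
$$|\partial_x^\alpha\partial_{y,h}^\beta f|\le C_{\alpha,\beta,\theta}\,\rho^{a-|\alpha|-\theta}\qquad\text{for all }\alpha,\beta\text{ and all }\theta>0 .$$
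We identify functions that agree near $K$. The definition is independent of the charts. The essential point is that $y$-derivatives do not lower the order $a$. Put $\mathcal A^\infty=\bigcap_a\mathcal A^a$.

**Lemma 3.1.**

(a) *We have $\mathcal A^a\mathcal A^{a'}\subset\mathcal A^{a+a'}$, $\partial_x\mathcal A^a\subset\mathcal A^{a-1}$ and $\partial_y\mathcal A^a\subset\mathcal A^a$. A smooth function of finitely many elements of $\mathcal A^0$, with values in a compact subset of its domain, lies in $\mathcal A^0$.*

(b) *If $f$ is a.h. of degree $a$, then $f^\sharp\in\mathcal A^a$, and its derivatives of order $k$ are $O(\rho^{a-k})$. In particular this applies to $\rho^a$.*

(c) *If $f\in\mathcal A^a$ vanishes on $\{d^\sharp=0\}$, then $f/d^\sharp\in\mathcal A^{a-1}$.*

(d) *If $f_k\in\mathcal A^{a_k}$ and $a_k\nearrow\infty$, there is $f$ with $f-\sum_{i<k}f_i\in\mathcal A^{a_k}$ for all $k$.*

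(e) *Elements of $\mathcal A^\infty$ extend smoothly by zero across $K$.*

*Proof.* Part (a) follows from the product and chain rules.

We use the following elementary fact. Suppose a function is smooth off a closed set, and each of its derivatives vanishes to infinite order on approach to that set. Then its extension by zero is smooth. Since $\rho\le C\operatorname{dist}(\cdot,K)$, this gives (e).

For (b), pure $x$-derivatives are bounded by scaling. Also
$$t\partial_t\big(t^af(x/t)\big)=t^a(af-z\cdot\nabla f)\big|_{z=x/t},\qquad af-z\cdot\nabla f=O_\infty(|z|^{a-\delta}).$$
By (3.1), a derivative of $f^\sharp$ involving $y$ is therefore bounded by $C\epsilon^{\delta-\theta}\rho^{a-\delta-|\alpha|}$. For $\theta<\delta$ this is at most $C\rho^{a-|\alpha|-\theta}$. Locally in $x\ne0$, all derivatives of $f^\sharp-f_\infty$ are $O(\epsilon^{\delta/2})$. Hence $f^\sharp$ is smooth across $\{y\in K,\ x\ne0\}$.

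Part (c) follows from (a) and (b) where $|d^\sharp|\ge\tau\rho$. Elsewhere apply (2.3) in each fibre. The maps $x\mapsto x-t\,d^\sharp\nabla_xd^\sharp$ have components in $\mathcal A^1$ and change $\rho$ by a bounded factor. Composition with them therefore preserves each $\mathcal A^a$.

For (d), take $f=\sum_k\chi(\rho/\sigma_k)f_k$. The cutoffs are bounded in $\mathcal A^0$ uniformly in $\sigma_k$. So we can choose $\sigma_k\to0$ so that the derivatives of order at most $k$ of the $k$-th term are bounded by $2^{-k}\rho^{a_k-1-|\alpha|}$. This gives the required estimates for every tail of the sum. ∎

**Lemma 3.2.** *Let $1<a'<a$ and $f\in\mathcal A^{a-2}$. There is $w\in\mathcal A^{a'}$ such that, near $K$,*
$$L_{S_y}(w|_{S_y})=f|_{S_y}\qquad\text{for all }y,h.$$

*Proof.* The equation is linear and acts fibre by fibre. After a cutoff in $\rho$ and a partition of unity in $y$, we may assume that $f$ is supported in one chart and defined for all $x$.

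Choose weights $\kappa\in(a',a)$ and $\kappa'\in(\kappa-1,\kappa)$ for which (2.2) holds. Then $|\partial_x^\alpha\partial^\beta_{y,h}f|\le C\rho^{\kappa-2-|\alpha|}$.

*We first solve on the cone.* Let $\zeta(z)=1-\chi(|z|)$. On the support of $\zeta^\sharp$ we have $\rho\simeq r$. So $(\zeta^\sharp f)|_{\mathbf C}$ and all its $(y,h)$-derivatives are bounded in $C^\infty_{\kappa-2}(\mathbf C\setminus\{0\})$.

Apply the right inverse (2.2), which does not depend on $(y,h)$. Extend the solution off $\mathbf C$ using the nearest point projection and the cutoff $\chi(d_\infty/(\tau r))$. This gives a function $v$ with
$$L_{\mathbf C}v=\zeta^\sharp f\ \text{ on }\mathbf C,\qquad|\partial_x^\alpha\partial_{y,h}^\beta v|\le Cr^{\kappa-|\alpha|}.$$
The function $w_1=\zeta^\sharp v\in\mathcal A^\kappa$ solves the problem for $y\in K$.

*We now correct on the smooth leaves.* For $y\notin K$ put
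$$\hat w_1(z,y,h)=w_1(\epsilon z,y,h),\qquad\hat f(z,y,h)=\epsilon^2f(\epsilon z,y,h).$$
By (3.1),
$$|\partial_z^\alpha\partial_{y,h}^\beta\hat w_1|+\langle z\rangle^2|\partial_z^\alpha\partial_{y,h}^\beta\hat f|\le C\epsilon^{\kappa-\theta}\langle z\rangle^{\kappa-|\alpha|}.$$
On $\mathbf C\cap\{|z|\ge2\}$ we have $L_{\mathbf C}\hat w_1=\hat f$. The end of $S$ is the graph over $\mathbf C$ of a function that is $O_\infty(1)$. Comparing corresponding points of $S$ and $\mathbf C$, we see that the error $\hat e=\hat f|_S-L_S(\hat w_1|_S)$ gains one power of $\langle z\rangle$:
$$|\nabla_S^k\partial^\beta_{y,h}\hat e|\le C\epsilon^{\kappa-\theta}\langle z\rangle^{\kappa-3-k}.$$

Apply (2.2) on $S$, with weight $\kappa'$, to $\hat e$. Extend the solution off $S$ using $\pi$ and $\chi(d/(\tau\langle z\rangle))$, and call the result $\hat w_2$. Set $w_2(x,y,h)=\hat w_2(x/\epsilon,y,h)$. Using (3.1) again,
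$$|\partial_x^\alpha\partial_{y,h}^\beta w_2|\le C\epsilon^{\kappa-\kappa'-\theta}\rho^{\kappa'-|\alpha|}.$$
Since $\kappa>\kappa'$, the function $w_2$ extends smoothly by zero to $\{y\in K,\ x\neq0\}$ and lies in $\mathcal A^\kappa$. Take $w=w_1+w_2$. ∎

## 4. Constant mean curvature to infinite order

For a metric $g$ and a function $\phi$, define
$$N=\big(|\nabla^g\phi+\phi T^\sharp|_g^2+b^\sharp\phi^2\big)^{1/2},\qquad X_g[\phi]=\frac{\nabla^g\phi+\phi T^\sharp}{N},\tag{4.1}$$
wherever $N>0$. We have $|X_g[\phi]|\le1$, and on $\{\phi=0\}$ this field is the unit normal. Its length is maximal there, so its divergence there is the mean curvature of $\{\phi=0\}$.

In coordinates, $X_g[\phi]$ is a fixed smooth function of
$$J[\phi]=\big(g,\ \rho T^\sharp,\ \rho^2b^\sharp,\ \phi/\rho,\ \partial_x\phi,\ \partial_y\phi\big).$$
We compare this with the bounded list
$$J_0=\big(\bar g,\ \rho T^\sharp,\ \rho^2b^\sharp,\ d^\sharp/\rho,\ \partial_xd^\sharp,\ 0\big).$$
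At $J_0$, (2.7) gives $N=1$ and $X=Z^\sharp$. Write $\mathcal M[\phi]=\operatorname{div}_{g_*}X_{g_*}[\phi]$.

**Proposition 4.1.** *There are $\Phi\in d^\sharp+\mathcal A^{3/2}$ and $e\in\mathcal A^\infty$ such that, near $K$ and off $K$, the hypersurface $\{\Phi(\cdot,h)=0\}$ has mean curvature $h+e$ in the metric $g_*$.*

*Proof.* The operator $\operatorname{div}_{g_*}$ differs from the Euclidean divergence in $x$ by terms that preserve each $\mathcal A^a$. Since $J[d^\sharp]-J_0\in\mathcal A^1$, we obtain
$$\mathcal M[d^\sharp]-p^\sharp d^\sharp\in\mathcal A^0.\tag{4.2}$$

Consider the analogue of $\mathcal M$ computed in each Euclidean fibre, using only $x$-derivatives. Let $\mathcal D:\mathcal A^a\to\mathcal A^{a-2}$ be its linearisation at $d^\sharp$.

Suppose $\phi\in d^\sharp+\mathcal A^{3/2}$ and $w\in\mathcal A^a$ with $a\ge3/2$. Then $J[\phi+tw]-J_0\in\mathcal A^{1/2}$, uniformly for $t\in[0,1]$. Also $w/\rho$ and $\partial_xw$ lie in $\mathcal A^{a-1}$, while $\partial_yw\in\mathcal A^a$. Differentiating (4.1) in $t$, integrating, and taking the divergence gives
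$$\mathcal M[\phi+w]-\mathcal M[\phi]-\mathcal Dw\in\mathcal A^{a-3/2}.\tag{4.3}$$

In a fibre, the zero set of $d^\sharp+tw$ has initial normal velocity $-w$. The derivative of its mean curvature at $t=0$ is therefore $L_{S_y}w$. We can compute the same derivative from the fibrewise divergence, which equals $p^\sharp d^\sharp$ at $t=0$. This gives
$$\mathcal Dw-p^\sharp w=L_{S_y}w\qquad\text{on }S_y.\tag{4.4}$$

We construct by induction $\phi_k\in d^\sharp+\mathcal A^{3/2}$ and $p_k\in p^\sharp+\mathcal A^{-3/2}$ with
$$e_k:=\mathcal M[\phi_k]-h-p_k\phi_k\in\mathcal A^{k/4}.$$
By (4.2), we may start with $\phi_0=d^\sharp$ and $p_0=p^\sharp$.

Put $a_k=(7+k)/4$. Lemma 3.2 gives $w_k\in\mathcal A^{a_k}$ with $L_{S_y}w_k=-e_k$. By (4.4) and Lemma 3.1(c),
$$e_k+\mathcal Dw_k-p^\sharp w_k=q_kd^\sharp\qquad\text{with }q_k\in\mathcal A^{a_k-3}.$$
Set $\phi_{k+1}=\phi_k+w_k$ and $p_{k+1}=p_k+q_k$. Then
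$$e_{k+1}=\big(\mathcal M[\phi_{k+1}]-\mathcal M[\phi_k]-\mathcal Dw_k\big)-(p_k-p^\sharp)w_k-q_k(\phi_{k+1}-d^\sharp).$$
Each of the three terms lies in $\mathcal A^{a_k-3/2}=\mathcal A^{(k+1)/4}$. This completes the induction.

Lemma 3.1(d) gives $\Phi$ and $\tilde p$ with $\Phi-\phi_k\in\mathcal A^{a_k}$ and $\tilde p-p_k\in\mathcal A^{a_k-3}$ for all $k$. Put $e=\mathcal M[\Phi]-h-\tilde p\,\Phi$. By (4.3), $e-e_k\in\mathcal A^{a_k-2}$ for all $k$. Hence $e\in\mathcal A^\infty$. ∎

## 5. Modelled sets and the deficit identity

From now on there are finitely many singular data, and $K=\bigcup_iK_i$. The notation of Section 3 is used near each $K_i$. Write $f=o_k(\rho^a)$ if the derivatives of each order $i\le k$ are $o(\rho^{a-i})$ as $\rho\to0$.

**Definition 5.1.** An open set $\Omega\subset M$ is *modelled* if $\Omega=\{\phi<0\}$, where $\phi$ is continuous on $M$, smooth on $M\setminus K$ with $0$ as a regular value there, and
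$$\phi-d^\sharp=o_3(\rho).$$
We write $\Sigma=\partial\Omega=\{\phi=0\}$ and $\Sigma^\circ=\Sigma\setminus K$.

At $y_0\in K_i$, the functions $t^{-1}\phi(tx,y_0+ty)$ converge locally uniformly to $d_\infty(x)$ as $t\to0$, because $\epsilon(y_0+ty)=o(t)$. So the blow-ups of $\Omega$ converge to $E_-\times\mathbb R^{\dim\Gamma_i}$. Thus a modelled set satisfies conclusion (2) of Theorem A in every metric conformal to $g_*$.

Isolated singularities with multiplicity-one strict tangent cones fit this definition, with $\Gamma=K$ finite and $\epsilon=0$. Indeed, by Simon's uniqueness theorem [S1, Theorem 5] and Schauder estimates, a constant mean curvature boundary is near such a point the graph over its cone of a function $u=o_3(r)$. Label the sides so that $E_-$ is the blow-up of $\Omega$. Extend $u$ off the cone by the nearest point projection and a conical cutoff, and take $\phi=d_\infty-u$. Away from $K$, patch $\phi$ to any smooth defining function.

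**Lemma 5.2.** *Let $\Omega=\{\phi<0\}$ be modelled. Let $g$ be a metric that equals $g_*$ at the points of $K$, and suppose $\Sigma^\circ$ has constant mean curvature $H$ in $g$. Then there are $\sigma_1>0$, a smooth vector field $X$ and a smooth function $P$ on $M\setminus K$ with the following properties.*

(a) *$|X|\le1$, $|X|=1$ near $\Sigma^\circ$, $X=\nu$ on $\Sigma^\circ$, and $|\nabla X|\le C/\rho$.*

(b) *$\operatorname{div}X=H+P\phi$, and $c\rho^{-2}\le P\le C\rho^{-2}$ on $U_{\sigma_1}\setminus K$.*

(c) *$\Omega$ has finite perimeter, and every set $E$ of finite perimeter satisfies*
$$\mathcal F_H(E)-\mathcal F_H(\Omega)=\int_{\partial^*E}\big(1-\langle X,\nu_E\rangle\big)+\int_{E\Delta\Omega}P|\phi| .\tag{5.1}$$

(d) *For $t>0$, $\sigma\le\sigma_1$ and measurable $E\subset M$,*
$$|\{|\phi|<t\}\cap U_\sigma|\le C\sigma^2t,\qquad\int_E|\phi|\ge c|E|^2 .$$

*Suppose in addition that $(\phi,g,H)$ depends smoothly on $h$, with the estimate in Definition 5.1 uniform in $h$. Then, for small $|h|$, the constants are uniform and $P$ is jointly continuous in $h$ and the point of $M\setminus K$.*

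*Proof.* Near $K$ there are two cases. Where $|d^\sharp|\ge\tau\rho$, we have $|\phi|\ge\tau\rho/2$. Every other point lies on a normal segment of $S_y$ in its fibre, along which $\phi$ has derivative $1+o(1)$ and $\rho$ varies by a bounded factor. On this segment $\phi$ has a zero within distance $2|\phi|$ of the point.

For the metric $g$ we have $J[\phi]-J_0=o_2(1)$. Hence $N\to1$ at $K$, and $X=X_g[\phi]$ satisfies $X-Z^\sharp=o_2(1)$. It follows that
$$\operatorname{div}X-H-p^\sharp\phi=o_1(\rho^{-1}).$$
The left side vanishes on $\Sigma^\circ$. In both of the cases above it is therefore $o(\rho^{-2})|\phi|$. This gives (b) near $K$, with $P=p^\sharp+o(\rho^{-2})$.

To extend $X$, cut off $T^\sharp$ and $b^\sharp$ outside a small neighbourhood of $K$. The function $N$ in (4.1) can then vanish only on a compact set disjoint from $\Sigma$. Add to $b^\sharp$ a smooth nonnegative function that is positive on this set and zero near $\Sigma$.

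Now (4.1) defines $X$ on $M\setminus K$, and (a) holds. The quotient $P=(\operatorname{div}X-H)/\phi$ is smooth because $0$ is a regular value of $\phi$. The same choices work for all small $|h|$ in a family, which gives the last assertion.

For (c), apply the divergence theorem to $(1-\chi(\rho/\sigma))X$ and let $\sigma\to0$. Since each $\Gamma_i$ has codimension at least eight, $\operatorname{div}X=O(1/\rho)$ is integrable, the gradients of the cutoffs tend to zero in $L^1$, and $\mathcal H^n(K)=0$. We obtain
$$\operatorname{Per}(\Omega)=\mathcal H^n(\Sigma)=\int_\Omega\operatorname{div}X<\infty,\qquad\int_{\partial^*E}\langle X,\nu_E\rangle=\int_E\operatorname{div}X .$$
Subtracting gives (5.1). This argument uses only (a) and (b).

For (d), work in a fibre $\mathbb R^{m+1}$ and use the two cases again. The points of the first kind in $\{|\phi|<t\}\cap U_\sigma$ satisfy $\rho\le\min(\sigma,Ct)$. The points of the second kind meet each normal segment in length at most $4t$, and $\mathcal H^m(S_y\cap B_{2\sigma})\le C\sigma^m$. Both sets have volume at most $C\sigma^mt\le C\sigma^2t$. Integrating in $y$ gives the first inequality.

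As $0$ is a regular value away from $K$, we also get $|\{|\phi|<t\}|\le Ct$. Hence $\int_E|\phi|\ge t(|E|-Ct)$. Take $t=|E|/(2C)$. ∎

## 6. Proof of Theorem A

### Step 1: closed hypersurfaces of mean curvature $h$

Let $\Phi_h=\Phi(\cdot,h)$ be given by Proposition 4.1 near each $K_i$. By transversality, there is a function $\phi_0$ on $M$ that equals $\Phi_0$ near $K$ and is smooth, with $0$ as a regular value, off $K$. For any such extension, and a small fixed $\sigma$, put
$$\phi_h=\phi_0+\chi(\rho/\sigma)(\Phi_h-\Phi_0),\qquad\Omega_h=\{\phi_h<0\},\qquad\Sigma_h=\partial\Omega_h .$$
For small $|h|$ these sets are modelled, uniformly in $h$. Also $\phi_h\to\phi_0$ uniformly as $h\to0$.

By a partition of unity, choose functions $e_h$ and $N_h>0$ on $M\setminus K$, smooth also in $h$, as follows. Near $K$ they equal the function $e$ of Proposition 4.1 and the function $N$ of (4.1) for $(g_*,\Phi_h)$. On $\Sigma_h^\circ$, the $g_*$-mean curvature is $h+e_h$ and $N_h=|\nabla\phi_h|$. Define
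$$f_h=-\frac{\phi_h\,e_h}{n\,N_h}.$$
Near $K$ this lies in $\mathcal A^\infty$. It is therefore smooth on all of $M$, jointly in $h$, and vanishes on $K$.

On $\Sigma_h^\circ$ we have $f_h=0$ and $n\,\partial_\nu f_h=-e_h$. Multiplying a metric by $\exp(2f)$ changes a mean curvature $H$ to $\exp(-f)(H+n\partial_\nu f)$. Hence $\Sigma_h^\circ$ has constant mean curvature $h$ in the metric $g_h'=\exp(2f_h)g_*$. Let $X_h,P_h,\sigma_1$ be given by Lemma 5.2.

### Step 2: both sides of $\Sigma_0$ may be assumed connected

No component $O$ of $M\setminus\Sigma_0$ is contained in $U_{\sigma_1}$. Otherwise $E=\Omega_0\Delta O$ would have boundary inside $\Sigma_0$, so that $\operatorname{Per}(E)\le\operatorname{Per}(\Omega_0)$. This contradicts (5.1) with $H=0$.

The compact set $M\setminus U_{\sigma_1}$ meets only finitely many components, since $\Sigma_0$ is smooth near it. So $M\setminus\Sigma_0$ has finitely many components.

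If one side is disconnected, join two of its components by an embedded arc in $M\setminus K$ transverse to $\Sigma_0$. Add a thin tube about the arc to that side, and round the corners. This removes from the other side thin tubes about finitely many arcs, which disconnects nothing because $\dim M\ge3$.

After finitely many such operations both sides are connected, and nothing has changed near $K$. Choose $\phi_0$ to define this new hypersurface, and repeat Step 1 with it.

### Step 3: positivity near the whole hypersurface

Let $\psi=1-\chi(4\rho/\sigma_1)$. For $\lambda>0$ put
$$f=\lambda\psi\phi_h^2,\qquad g_h=\exp(2f)g'_h,\qquad\tilde X_h=\exp(-f)X_h .$$
The metric $g_h$ is smooth, and $\Sigma^\circ_h$ still has mean curvature $h$. Moreover
$$\operatorname{div}_{g_h}\tilde X_h=\exp(-f)\big(h+P_h\phi_h+nX_hf\big)=:h+\tilde P_h\phi_h .$$
Here $\tilde P_h=P_h$ on $U_{\sigma_1/4}$. On $\Sigma_h^\circ$,
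$$\tilde P_h=P_h+2n\lambda\psi|\nabla\phi_h|.$$

Fix $\lambda$ so large that $\tilde P_0>0$ on $\Sigma_0^\circ$. By compactness, there is an open neighbourhood $\mathcal N$ of $\Sigma_0$ such that $\tilde P_h\ge c$ on $\mathcal N\setminus K$ for all small $|h|$. Outside $\mathcal N$, the function $\tilde P_h$ is uniformly bounded.

For the rest of this section, unmarked volumes and perimeters refer to $g_h$. All constants are uniform for small $|h|$. Identity (5.1) holds for $\tilde X_h$, and together with Lemma 5.2(d) it gives
$$\operatorname{Per}(E)-\operatorname{Per}(\Omega_h)\ge c|E\Delta\Omega_h|^2-|h|\,\big||E|-|\Omega_h|\big|-C|(E\Delta\Omega_h)\setminus\mathcal N|\tag{6.1}$$
for every set $E$ of finite perimeter.

### Step 4: inflating the two sides

By Step 2, there are connected smooth domains $D_-\Subset\Omega_0$ and $D_+\Subset M\setminus\overline{\Omega_0}$ that together cover $M\setminus\mathcal N$.

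Let $D^s_\pm$ be their open $s$-neighbourhoods in $g_*$, for $0<s\le s_0$. If $s_0$ is small, these are uniformly bi-Lipschitz to $D_\pm$. For small $|h|$, their closures lie on the corresponding sides of $\Sigma_h$. The relative isoperimetric inequality gives, uniformly in $s$,
$$|G\cap D_\pm|\le\tfrac12|D_\pm|\quad\Longrightarrow\quad|G\cap D^s_\pm|^{\frac n{n+1}}\le C\operatorname{Per}(G;D^s_\pm).\tag{6.2}$$

Let $\psi_\pm$ be smooth nonincreasing functions of the distance to $D_\pm$, equal to $1$ near $\overline{D_\pm}$ and supported in $D_\pm^{s_0}$. For a large number $\Lambda$, set
$$h=H/\Lambda,\qquad w=1+(R_--1)\psi_-+(R_+-1)\psi_+,\qquad\hat g=w^2g_h .$$
By the intermediate value theorem, we can choose $R_\pm>1$ so that
$$|\Omega_h|_{\hat g}=\Lambda^{n+1}v_-,\qquad|M\setminus\Omega_h|_{\hat g}=\Lambda^{n+1}v_+ .$$
Then $c\Lambda\le R_\pm\le C\Lambda$.

Since $w=1$ near $\Sigma_h$, the metric $g=\Lambda^{-2}\hat g$ and the set $\Omega=\Omega_h$ satisfy (1), (2) and (3). It remains to prove (4) for large $\Lambda$, and by scaling we may do so in $\hat g$.

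Fix $A_0$ with $A_0\ge\operatorname{Per}(\Omega_h)+1$ for all small $|h|$. Let $|E|_{\hat g}=|\Omega|_{\hat g}$. We may assume $\operatorname{Per}_{\hat g}(E)\le A_0$, since otherwise (4) holds with a small enough constant.

For $1\le t<R_\pm$, the set $D_\pm(t)=\{w>t\}\cap D_\pm^{s_0}$ is one of the $D_\pm^s$. For $t\ge R_\pm$ it is empty. Let $G_\pm$ be whichever of $E$ and $M\setminus E$ occupies at most half of $D_\pm$. Put
$$m_\pm(t)=|G_\pm\cap D_\pm(t)|,\qquad\Pi(t)=\operatorname{Per}(E;\{w>t\}).$$
We have $t^n\Pi(t)\le A_0$. So (6.2) gives
$$m_\pm(t)\le C\,\Pi(t)^{1+1/n}\le C\,\Pi(t)/t\le Ct^{-n-1}.\tag{6.3}$$

By the layer-cake formula, the $\hat g$-volumes of $G_-\cap\Omega$ and $G_+\setminus\Omega$ are at most
$$|M|+\int_1^{R_\pm}(n+1)t^nm_\pm(t)\,dt\le C\log\Lambda .$$
The four choices of $(G_-,G_+)$ therefore force $|E|_{\hat g}$ to lie within $C\log\Lambda$ of one of the four numbers
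$$0,\qquad\Lambda^{n+1}v_-,\qquad\Lambda^{n+1}v_+,\qquad\Lambda^{n+1}(v_-+v_+).$$
But $|E|_{\hat g}=\Lambda^{n+1}v_-$. So for large $\Lambda$ we must have $G_-=M\setminus E$ and $G_+=E$, after possibly replacing $E$ by its complement when $v_-=v_+$. Hence
$$m_-(t)+m_+(t)=|(E\Delta\Omega)\cap\{w>t\}|.$$

Let
$$I=\operatorname{Per}_{\hat g}(E)-\operatorname{Per}(E)=\int_1^\infty nt^{n-1}\Pi(t)\,dt .$$
By (6.3),
$$\int_{E\Delta\Omega}(w^{n+1}-1)=\int_1^\infty(n+1)t^n\big(m_-(t)+m_+(t)\big)\,dt\le CI .$$
The sets $E$ and $\Omega$ have equal $\hat g$-volume, and $w\ge c\Lambda$ outside $\mathcal N$. Consequently
$$\big||E|-|\Omega|\big|\le CI,\qquad|(E\Delta\Omega)\setminus\mathcal N|\le C\Lambda^{-n-1}I .$$
Inserting these bounds in (6.1), we get
$$\operatorname{Per}_{\hat g}(E)-\operatorname{Per}_{\hat g}(\Omega)\ge c|E\Delta\Omega|^2+\big(1-C|H|\Lambda^{-1}-C\Lambda^{-n-1}\big)I .$$
The constants do not depend on $E$ or $\Lambda$. Fix $\Lambda$ so large that the bracket is positive. For this $\Lambda$ the metrics $\hat g$ and $g_h$ are comparable, and (4) follows. ∎

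## 7. Proof of Theorem B

Take $X,P,\sigma_1$ from Lemma 5.2 with $g=g_*$. On $\Sigma^\circ$ put
$$B=\nabla_\nu X,\qquad q=P|\nabla\phi|=\partial_\nu\operatorname{div}X .$$
Then $|A|+|B|\le C/\rho$, and $q\simeq\rho^{-2}$ near $K$. Formula (2.4) and an integration by parts give
$$Q(u)=\int_{\Sigma^\circ}|\nabla u+uB|^2+qu^2\tag{7.1}$$
for $u\in C_c^\infty(\Sigma^\circ)$. By continuity, the same holds for all $u\in\mathcal W$.

Any $u\in H^1_{\rm loc}(\Sigma^\circ)$ with $\int(|\nabla u|^2+\rho^{-2}u^2)<\infty$ belongs to $\mathcal W$. Indeed, $(1-\chi(\rho/\sigma))u\to u$ in this norm as $\sigma\to0$.

Let $\iota=1$ in the volume-constrained case and $\iota=0$ otherwise. Write $\mathcal E(E)=\mathcal F_H(E)-\mathcal F_H(\Omega)$. If the theorem fails, there are sets $E_j$ with
$$0<\alpha_j:=|E_j\Delta\Omega|\to0,\qquad\mathcal E(E_j)<\alpha_j^2/j,\qquad\iota(|E_j|-|\Omega|)=0 .$$

**Step 1: selection.** By (5.1), there is $C_0>0$ with $\mathcal E(E)\ge-C_0|E\Delta\Omega|$ for all $E$. By the direct method, choose a minimiser $F_j$ of
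$$\mathcal E(E)+\iota\big||E|-|\Omega|\big|+2C_0\big||E\Delta\Omega|-\alpha_j\big| .$$
Put $\beta_j=|F_j\Delta\Omega|$. Comparison with $E_j$ gives
$$\mathcal E(F_j)+\iota\big||F_j|-|\Omega|\big|+2C_0|\beta_j-\alpha_j|\le\alpha_j^2/j .\tag{7.2}$$
Hence $\alpha_j/2\le\beta_j\le3\alpha_j$ for large $j$.

The sets $F_j$ converge to $\Omega$ in $L^1$. They satisfy $\operatorname{Per}(F_j)\le\operatorname{Per}(E)+C|E\Delta F_j|$ for all $E$, with $C$ independent of $j$. We use two standard facts about such almost minimisers (see [Mag, Chapters 21 and 26]; on a manifold, use the density estimates and Allard's theorem):

- up to null sets, $F_j\Delta\Omega$ lies in arbitrarily small neighbourhoods of $\Sigma$ for large $j$;
- over each compact subset of $\Sigma^\circ$, the boundary $\partial F_j$ is eventually the normal graph of a function $u_j$, and $u_j\to0$ in $C^1$.

Put $\Sigma_\sigma=\Sigma\setminus U_\sigma$. For fixed $\sigma$ and large $j$, the set $F_j\Delta\Omega$ consists of the region between $\Sigma_\sigma$ and the graph over it, together with a subset of $U_{2\sigma}$.

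**Step 2: bounds.** Let $\sigma_2=\sigma_1/2$, and define $a_j>0$ by
$$a_j^2=\beta_j^2+\int_{\Sigma_{\sigma_2}}u_j^2 .$$
Then $a_j\to0$. Over the region between $\Sigma_{\sigma_2}$ and its graph, the integral of $(1+|P|)|\phi|$ is at most $Ca_j^2$. On the rest of $F_j\Delta\Omega$ we have $P\ge c$. So (5.1) and (7.2) give $\limsup_j\mathcal E(F_j)/a_j^2\le0$, and
$$\int_{\partial^*F_j}\big(1-\langle X,\nu_{F_j}\rangle\big)+\int_{F_j\Delta\Omega}|\phi|+\iota\big||F_j|-|\Omega|\big|\le Ca_j^2 .\tag{7.3}$$

Fix $\sigma\le\sigma_2$. On the graph over $\Sigma_\sigma$ we have $|X|=1$, so $1-\langle X,\nu_{F_j}\rangle=\frac12|X-\nu_{F_j}|^2$. After parallel transport along normal geodesics,
$$X-\nu_{F_j}=\nabla u_j+u_jB+o(|u_j|+|\nabla u_j|).$$
Along the normal segment from $\Sigma$ to the graph, the integral of $|\phi|$ is $\frac12(|\nabla\phi|+o(1))u_j^2$, and that of $P|\phi|$ is $\frac12(q+o(1))u_j^2$.

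By (7.3), the functions $u_j/a_j$ are therefore bounded in $H^1_{\rm loc}(\Sigma^\circ)$. A subsequence converges to some $u$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.

**Step 3: the limit has $Q(u)\le0$.** Both integrands in (5.1) are nonnegative on $U_{2\sigma}$. Discard the contributions that do not lie over $\Sigma_\sigma$, and use lower semicontinuity. This gives
$$\int_{\Sigma_\sigma}|\nabla u+uB|^2+qu^2\le0\qquad\text{for every }\sigma\le\sigma_2 .$$
Let $\sigma\to0$. Near $K$ we have $q\ge c\rho^{-2}$ and $|B|\le C/\rho$, so monotone convergence shows that $u\in\mathcal W$. By (7.1), $Q(u)\le0$.

**Step 4: no volume concentrates at $K$.** By Lemma 5.2(d) and (7.3), for every $t>0$,
$$|(F_j\Delta\Omega)\cap U_{2\sigma}|\le C\sigma^2t+Ca_j^2/t .$$
With $t=a_j/\sigma$ the right side is $C\sigma a_j$, where $C$ is independent of $\sigma$ and $j$. Letting $j\to\infty$ and then $\sigma\to0$ gives
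$$\frac{\beta_j}{a_j}\to\int_{\Sigma^\circ}|u|,\qquad\frac{|F_j|-|\Omega|}{a_j}\to\int_{\Sigma^\circ}u .$$

The definition of $a_j$ now yields
$$\Big(\int_{\Sigma^\circ}|u|\Big)^2+\int_{\Sigma_{\sigma_2}}u^2=1,$$
so $u\ne0$. If $\iota=1$, then (7.3) gives $\int u=0$. In either case $Q(u)\le0$ contradicts the hypothesis. ∎

**Remark.** Apply (7.1) to the field $\tilde X_h$ of Section 6. It shows that the boundaries in Theorem A satisfy $Q(u)\ge c\int\rho^{-2}u^2$ for all $u\in\mathcal W$. So they are strictly stable, as are the examples of [MN2, Theorem 6].
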